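\documentclass[reqno,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\res}{\mathop{\hbox{\vrule height 7pt width .5pt depth 0pt
\vrule height .5pt width 6pt depth 0pt}}\nolimits}
\newcommand{\Haus}[1]{{\mathscr S}^{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathsf{p}}
\newcommand{\exc}{\mathfrak{e}}
\newcommand{\tr}{\mathop{\rm tr}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The theorems of Marstrand and Preiss\\ in Wiener spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
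We characterize the surface measures of an infinite-dimensional
Gaussian space by the short-time behaviour of the Ornstein-Uhlenbeck
semigroup. A measure satisfying the growth bound of codimension $k$
has a positive density at almost every point if and only if $k$ is an
integer and the measure is a weighted Hausdorff-Gauss measure on
countably many Cameron-Martin Lipschitz graphs. Allard's
rectifiability theorem for stationary varifolds in Wiener spaces
follows.
\end{abstract}

\section{Introduction}

Let $X$ be a separable Banach space with a Gaussian probability
measure $\gamma$ and Cameron-Martin space $H$. Surface measures of
finite codimension in $(X,\gamma)$ were constructed by Airault and
Malliavin \cite{AM} on level sets of smooth maps, and by Feyel and de
La Pradelle \cite{FP} on general Borel sets. In this paper we ask how
such measures can be recognized: does the infinitesimal size of a
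measure force it to be a surface measure, when nothing is assumed on
the set where it lives?

In $\R^N$ the answer is given by two classical theorems, for which we
refer to \cite{DL}. Suppose that a nonzero Radon measure $m$ satisfies
\begin{equation}\label{classical}
0<\lim_{r\downarrow0}\frac{m(B_r(x))}{r^s}<\infty
\qquad\text{for $m$-a.e. $x$.}
\end{equation}
Marstrand \cite{Mar2} proved that $s$ is an integer. Preiss \cite{Pr},
after the work of Besicovitch \cite{Bes}, Marstrand \cite{Mar1} and
Mattila \cite{Mat}, proved that $m$ is absolutely continuous with
respect to the $s$-dimensional Hausdorff measure on countably many
Lipschitz graphs. His proof rests on the compactness of blow-ups and
on a deep rigidity property of their limits, the uniform measures.

There are three obstacles to an infinite-dimensional theory.
\begin{itemize}
\item[(i)] Balls cannot be used. They do not differentiate Gaussian
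measures \cite{Pr0}. Moreover the curve $t\mapsto\chi_{[0,t]}$ in
$L^2(0,1)$ carries a purely unrectifiable measure which satisfies
\eqref{classical} with $s=2$.
\item[(ii)] The unit sphere of $H$ is not compact, so that a weak
limit of surface measures can lose its codimension. For instance, the
normalized surface measures of the coordinate hyperplanes converge to
$\gamma$.
\item[(iii)] Gaussian averages around a point at two different scales
are mutually singular. Hence there is no doubling property, and no
covering argument is available.
\end{itemize}
For sets of finite perimeter much has nevertheless been achieved. Hino
\cite{Hino} represented the perimeter as a Hausdorff-Gauss measure,
and Ambrosio, Miranda and Pallara \cite{AMP} showed that it is
concentrated on Sobolev graphs. Ambrosio and Figalli \cite{AF} proposed
to define densities by means of the Ornstein-Uhlenbeck semigroup $T_t$,
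and identified the perimeter with the measure $\Haus{\infty-1}$ on the
points of density $1/2$. Convergence to halfspaces was then obtained in
\cite{AFR}. All these results start from an integration by parts
formula and deduce information on densities. We are not aware of any
result in the opposite direction.

Following the point of view of \cite{AF}, we replace the ratio in
\eqref{classical} by the density of $T_t^*\mu$. Set
$\sigma_t=\sqrt{1-e^{-2t}}$.

\begin{definition}[Regular measures and their density]\label{dreg}
Let $k>0$ be a real number. A finite positive Borel measure $\mu$ in
$X$ is $k$-regular if, for some constant $M$,
\begin{equation}\label{growth}
(2\pi\sigma_t^2)^{k/2}\,T_t^*\mu\leq M\gamma\qquad\forall t>0.
\end{equation}
Writing $T_t^*\mu=u_t\gamma$, we set
$\Theta^\mu_t:=(2\pi\sigma_t^2)^{k/2}\,T_{t/2}u_{t/2}$.
\end{definition}

Here $T_{t/2}$ is given pointwise by Mehler's formula. This defines
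$\Theta_t^\mu$ at $\mu$-a.e. point, and we always use the version which
is continuous in $t$, see Lemma~\ref{lapprox}. Condition \eqref{growth}
corresponds to Frostman's bound $m(B_r(x))\leq Cr^{N-k}$; for
hypersurfaces it appears in \cite[Proposition~3.2]{AF}.

A \emph{Lipschitz graph of codimension $k$} is a set
$\{w+u(w):\ w\in Y\}$, where $X=Y\oplus F$ is an orthogonal splitting
with $\dim F=k$, as in Section~\ref{sprel}, and $u:Y\to F$ is a Borel
map with $|u(w+h)-u(w)|\leq C|h|_H$ for $w\in Y$ and $h\in H\cap Y$. A
Borel set contained in countably many such graphs is \emph{rectifiable
of codimension $k$}. Our main result is the following.

\begin{theorem}\label{tmain}
Let $k>0$ and let $\mu$ be a nonzero $k$-regular measure in
$(X,\gamma)$. The following properties are equivalent:
\begin{itemize}
\item[(a)] for $\mu$-a.e. $x$ the limit
$\lim_{t\downarrow0}\Theta_t^\mu(x)$ exists and is positive;
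\item[(b)] $k$ is an integer and
$\mu=\theta\,\Haus{\infty-k}\res\Sigma$, with $\Sigma$ rectifiable of
codimension $k$ and $\theta$ a positive Borel function.
\end{itemize}
In this case the limit in (a) equals $\theta(x)$ for $\mu$-a.e. $x$.
\end{theorem}

Every measure as in (b) is a countable sum of regular ones, by
Proposition~\ref{pgraph}, so the theorem describes all rectifiable
measures up to countable decomposition. In finite dimensions
\eqref{growth} can always be achieved by such a decomposition, and the
theorems of Marstrand and Preiss are a special case
(Remark~\ref{rclassical}). They are not used in the proof.

The implication from (a) to (b) has two parts. In Section~\ref{sflat}
we find almost flat blow-ups. This is an induction on the number of
normal directions, in the spirit of Marstrand's dimension reduction,
and as in \cite{Pr,KP} it exploits the smoothness of Gaussian
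averages. The main part, in Section~\ref{spersist}, shows that flatness
persists at all smaller scales. It needs no rigidity theorem for
uniform measures. As in the Marstrand-Mattila criterion we project the
measure on an approximate tangent space. The Ornstein-Uhlenbeck
evolution $U$ of the projected measure gives a martingale with mean
close to $1$. Projections shorten distances, so at the points of the
measure we have $U\geq\Theta\approx1$, and $U-\Theta$ is the squared
deviation from flatness. If we knew that $U\geq1$ everywhere, then
$U-1$ would be a nonnegative martingale with a very small mean, and it
would stay small forever on most paths. The difficulty is that the
inequality is known only on a set which might be negligible. We prove
that, while the deviation is at most $\eta$, one has
$U\geq1-\eta^{11/10}$ with very high probability. Hypercontractivity
then makes the exceptions summable over all scales.

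As an application we obtain Allard's rectifiability theorem \cite{All}
for stationary varifolds, where no growth assumption is needed. A
\emph{varifold of codimension $k$} is a finite measure $V$ on the pairs
$(x,Q)$, with $x\in X$ and $Q$ an orthogonal projection of rank $k$ in
$H$. Its weight $\mu$ is the first marginal. We call $V$
\emph{stationary} if the first variation of the Gaussian area vanishes,
see \eqref{stationary}.

\begin{corollary}\label{callard}
The weight $\mu$ of a stationary varifold of codimension $k$ is
$k$-regular, the limit $\theta=\lim_{t\downarrow0}\Theta_t^\mu$ exists
$\mu$-a.e., and
$$
\mu\res\{\theta>0\}=\theta\,\Haus{\infty-k}\res\Sigma
$$
for a rectifiable set $\Sigma$ of codimension $k$.
\end{corollary}

One question is left open. We do not know whether, in infinite
dimensions, the existence of a finite and positive density already
implies that $\mu$ is a countable sum of regular measures.

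\section{Notation and preliminary results}\label{sprel}

The measure $\gamma$ is centered and nondegenerate, and \cite{Bog} is
our reference for Gaussian analysis. Let $\tilde H\subset H$ be the set
of vectors $h$ whose Wiener integral $\hat h$ belongs to $X^*$. A
finite-dimensional space $F\subset\tilde H$ induces a splitting
$X=Y\oplus F$, with $Y=\bigcap_{h\in F}\ker\hat h$ and
$\gamma=\gamma_Y\otimes\gamma_F$. We then write $x=(w,z)$, $w=\pi x$
and $z=Qx$. We fix an orthonormal basis $(h_i)\subset\tilde H$ of $H$
such that the $\hat h_i$ separate the points of $X$. We set
$\Pi_N=(\hat h_1,\ldots,\hat h_N)$ and identify $\R^N$ with the span of
$h_1,\ldots,h_N$. The standard Gaussian density of $\R^N$ is $G_N$, and
norms of tensors are Hilbert-Schmidt norms.

From now on $k$ and $M$ are fixed, and ``regular'' means that
\eqref{growth} holds. Constants may depend on $k$, $M$ and on the
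exponents involved, but \emph{never on the dimension}.

\subsection{The OU semigroup and the density}

For bounded Borel $f$ we have
$T_tf(x)=\int f(e^{-t}x+\sigma_ty)\,d\gamma(y)$ and
$\int f\,dT_t^*\mu=\int T_tf\,d\mu$. Put $\ell_t=e^t\sigma_t$. In
finite dimensions $\Theta_t^\mu$ is smooth, and we define
$$
J_t^\mu:=\bigl(\Theta^\mu_t,\ \ell_t\nabla\Theta^\mu_t,\
\ell_t^2\nabla^2\Theta^\mu_t\bigr),\qquad e_Q:=(1,0,-Q).
$$
If $\mu$ is the surface measure of $\ker Q$, then
$\Theta_t^\mu(x)=\exp(-|Qx|^2/2\ell_t^2)$, so that $J^\mu_t=e_Q$ on
$\ker Q$. The next lemma defines $J_t^\mu$ in general.

\begin{lemma}\label{lapprox}
Let $\mu$ be regular. Then $\mu^N:=(\Pi_N)_\#\mu$ is regular, and
$J_t^{\mu^N}\circ\Pi_N$ converges in $L^2(\mu;C(I))$ for every compact
interval $I\subset(0,\infty)$. The first component of the limit
$J_t^\mu$ is a version of $\Theta_t^\mu$. In finite dimensions
\begin{equation}\label{dt}
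\int|t\,\partial_tJ_t^\mu|^2\,d\mu\leq C\mu(X)\qquad\forall t\in(0,1].
\end{equation}
\end{lemma}
\begin{proof}
The density $u_t^N$ of $T_t^*\mu^N$ is the conditional expectation of
$u_t$ given $\Pi_N$. Hence $\mu^N$ is regular and $u^N_t\to u_t$ in
$L^2(\gamma)$. By Jensen's inequality and \eqref{growth},
$\|T_sf\|_{L^2(\mu)}\leq C\sigma_s^{-k/2}\|f\|_{L^2(\gamma)}$. Using
$\nabla T_s=e^{-s}T_s\nabla$ and the Hermite expansion, we get for
cylindrical $f$, $i\leq1$ and $d\leq2$
$$
\|\partial_t^i\nabla^dT_tf\|_{L^2(\mu)}
\leq Ct^{-i-d/2}\sigma_t^{-k/2}\|f\|_{L^2(\gamma)}.
$$
With $f=u_s^N-u_s^{N'}$ and $s<\min I$ this gives the convergence. The
limit is identified by writing $u^N_t=T_{t/2}u^N_{t/2}$. With
$f=u_{t/2}$, whose squared norm is at most $C\sigma_t^{-k}\mu(X)$, it
gives \eqref{dt}.
\end{proof}

\subsection{Differentiation}

The following substitute for the Lebesgue differentiation theorem uses
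Rota's reverse martingale argument, see \cite{St}.

\begin{lemma}\label{ldiff}
Let $\mu$ be regular and let $f\geq0$ be bounded and Borel. Then
$\Theta_t^{f\mu}-f\Theta_t^\mu\to0$ as $t\downarrow0$, $f\mu$-almost
everywhere. In finite dimensions we also have
$\|\sup_t\Theta_t^{f\mu}\|_{L^2(\mu)}\leq C\|f\|_{L^2(\mu)}$.
\end{lemma}
\begin{proof}
Let $W$ be the OU process with initial distribution $\mu$, and let
$f_t$ be the conditional expectation of $f(W_0)$ given
$(W_s)_{s\geq t}$. By the Markov property, $f_t$ is the density of
$T_t^*(f\mu)$ with respect to $T_t^*\mu$, evaluated at $W_t$. Therefore
$$
\Theta_{2t}^{f\mu}(x)=(2\pi\sigma_{2t}^2)^{k/2}\,
\E\bigl[u_t(W_t)f_t\mid W_0=x\bigr],\qquad
(2\pi\sigma_{2t}^2)^{k/2}u_t\leq2^{k/2}M.
$$
Since paths are continuous, the bounded martingale $f_t$ converges a.s.
to $f(W_0)$ as $t\downarrow0$ along the rationals. The two statements
follow from dominated convergence and from Doob's inequality, together
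with continuity in $t$.
\end{proof}

\subsection{Hausdorff measures and Lipschitz graphs}

Let $k$ be an integer. For a space $F'\subset\tilde H$ of dimension
$m\geq k$ and the associated splitting $X=Y'\oplus F'$, set
$$
\Haus{\infty-k}_{F'}(A):=\int_{Y'}\int_{\{z:\ (w,z)\in A\}}
G_m\,d\Haus{m-k}\,d\gamma_{Y'}(w),
$$
where $\Haus{m-k}$ is the spherical Hausdorff measure. These measures
increase with $F'$ \cite{FP}. As in \cite{AF}, $\Haus{\infty-k}$ is
their supremum.

\begin{proposition}\label{pgraph}
Let $\Gamma$ be a Lipschitz graph of codimension $k$ and
$\mu=\Haus{\infty-k}\res\Gamma$. Then $\mu$ satisfies \eqref{growth}
for some $M$, the measure $\pi_\#\mu$ is equivalent to $\gamma_Y$, and
$\Theta_t^\mu\to1$ $\mu$-a.e. as $t\downarrow0$.
\end{proposition}
\begin{proof}
The map $u$ defining $\Gamma$ belongs to $W^{1,2}(\gamma_Y)$ and has
bounded gradient \cite[\S5.11]{Bog}. Put
$\mathcal J=\det(I+\nabla u\nabla u^*)^{1/2}$. Apply the area formula
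to the sections parallel to $F'\supset F$ and let $F'$ increase. This
shows that $\mu$ is the image of $G_k(u)\mathcal J\gamma_Y$ under
$w\mapsto(w,u(w))$. Hence
$$
\Theta_t^\mu(w,z)=\int_Y
\exp\Bigl(-\frac{|u(w_t)-e^{-t}z|^2}{2\sigma_t^2}\Bigr)
\mathcal J(w_t)\,d\gamma_Y(g),\qquad w_t:=e^{-t}w+\sigma_tg,
$$
and \eqref{growth} holds with $M=\sup\mathcal J$.

Let $t\downarrow0$ along the rationals. Since
$\int_0^\infty\|\partial_sT_su\|_2^2\,ds<\infty$, the Cauchy-Schwarz
inequality gives $T_tu(w)-u(w)=o(\sqrt t)$ for a.e. $w$ (compare
\cite{ABT}). The a.e. convergence of $T_t$ on bounded functions
\cite{St} gives $\nabla u(w_t)\to\nabla u(w)$ in $L^2(d\gamma_Y(g))$
for a.e. $w$. By the Poincar\'e inequality in $g$, the quotient
$(u(w_t)-e^{-t}u(w))/\sigma_t$ then converges in $L^2$ to a centered
Gaussian vector with covariance $\nabla u\nabla u^*(w)$. Thus
$\Theta_t^\mu(w,u(w))\to\mathcal J(w)^{-1}\mathcal J(w)=1$.
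\end{proof}

\section{Finite-dimensional facts}

In this section and in the next two we work in $\R^N$.

\subsection{Caloric functions}

Let $B$ be a standard Brownian motion starting at $0$. We call a
function $f(y,a)$ with values in a Hilbert space \emph{caloric} if
$\partial_af+\frac12\Delta f=0$ and its derivatives have polynomial
growth. Then $f(B_a,a)$ is a martingale, and $\|f(a)\|_p$ denotes its
$L^p$ norm. The Hermite expansion reads
\begin{equation}\label{hermite}
\|f(a)\|_2^2=\sum_{d\geq0}\frac{a^d}{d!}|\nabla^df(0,0)|^2.
\end{equation}
Applying it from an arbitrary starting point we get, for $a<b$ and
$p\geq2$,
\begin{equation}\label{gradient}
\|\nabla f(a)\|_p\leq\frac{\|f(b)\|_p}{\sqrt{b-a}},\qquad
\|\nabla^df(a)\|_\infty\leq\frac{\sqrt{d!}\,\|f(b)\|_\infty}{(b-a)^{d/2}}.
\end{equation}
Nelson's hypercontractive inequality \cite[\S5.5]{Bog} states that, for
any function $g$,
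\begin{equation}\label{nelson}
\|\E[g(B_b)\mid B_a]\|_p\leq\|g(B_b)\|_q\qquad
\text{if $1<q\leq p$ and $(p-1)a\leq(q-1)b$.}
\end{equation}
With $p=2$, $q=13/7$ and H\"older's inequality it yields
\begin{equation}\label{smallset}
\|\E[g(B_b)\mid B_a]\|_2^2\leq\PP(g(B_b)\neq0)^{1/13}\,\|g(B_b)\|_2^2
\qquad\text{if $a\leq 6b/7$.}
\end{equation}

We need two lemmas. The first is a trace inequality. Given $b>0$ and a
finite measure $\nu$, let $\PP_\nu$ be the mixture of the Brownian
bridges on $[0,b]$ from $0$ to a point distributed according to $\nu$.
For $a<b$, on the events up to time $a$ it has density $h(B_a,a)$ with
respect to $\PP$, where $h$ is caloric.

\begin{lemma}\label{ltrace}
Let $p>k$, $p\geq2$ and $0<r\leq b$. Assume that
$h(\cdot,b-s)\leq\Lambda(r/s)^{k/2}$ for $0<s\leq r$. If $f$ is caloric
on $[0,b]$, then
$$
\E_\nu|f(B_b,b)-f(B_{b-r},b-r)|^p\leq C\Lambda r^{p/2}\|\nabla f(b)\|_p^p.
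$$
\end{lemma}
\begin{proof}
By the Burkholder-Davis-Gundy inequality in Hilbert spaces, the
increment of $f(B_a,a)$ between the times $b-2^{-i}r$ and
$b-2^{-i-1}r$ has norm at most $C(2^{-i}r)^{1/2}\|\nabla f(b)\|_p$ in
$L^p(\PP)$. Passing to $L^p(\PP_\nu)$ costs a factor
$(\Lambda2^{(i+1)k/2})^{1/p}$. The resulting series converges because
$p>k$.
\end{proof}

The second is a unique continuation property. Its proof is a zero-one
law based on Gaussian rotations.

\begin{lemma}\label{luc}
Let $f_n$ be real caloric functions on $\R^{N_n}\times[0,15/16]$,
uniformly bounded. Assume that $\PP(|f_n(B_{a_n},a_n)|\leq\eps_n)\geq c$
with $a_n\in[1/4,1/2]$, $\eps_n\to0$ and $c>0$. Then
$\|f_n(7/8)\|_2\to0$.
\end{lemma}
\begin{proof}
Let $g,g'$ be independent copies of $B_{a_n}$ and set
$\xi_n(\alpha)=f_n(g\cos\alpha+g'\sin\alpha,a_n)$. This is a stationary
process on the circle. The Hermite component of degree $d$ contributes
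a trigonometric polynomial of degree at most $d$. So, by
\eqref{hermite}, the $j$-th Fourier coefficient of $\xi_n$ has second
moment at most $C(8/15)^{|j|}$. Along a subsequence $\xi_n$ therefore
converges in law to a stationary process $\xi$ with real analytic
paths, and $\xi(0)$, $\xi(\pi/2)$ are independent.

We have $\beta:=\PP(\xi(0)=0)\geq c$. A nonzero path has finitely many
zeros, so stationarity and Fubini's theorem give
$\beta=\PP(\xi\equiv0)\leq\beta^2$. Thus $\beta=1$ and
$\|f_n(a_n)\|_2\to0$. By \eqref{hermite} each $\nabla^df_n(0,0)$ tends
to $0$, and the bound at time $15/16$ controls the tail of the series
at time $7/8$.
\end{proof}

\subsection{Slices and blow-ups}

Let $\mu$ be regular. With
$\kk_s(y):=(2\pi s)^{-(N-k)/2}e^{-|y|^2/2s}$ we have
\begin{equation}\label{kernel}
K_t(x,A):=\Theta_t^{\chi_A\mu}(x)=\int_A
\kk_{\sigma_t^2}(x'-e^{-t}x)\,\frac{d\mu(x')}{G_N(x')}.
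\end{equation}
The measure $K_t(x,dx')\,d\mu(x)$ is symmetric, and its marginals are
at most $M\mu$.

Near a point it is convenient to turn the OU process into a Brownian
motion. Fix $x\in\R^N$ and $\tau>0$, and for $0\leq a<b$ set
$$
\Phi_a(y):=\frac{x+\sqrt\tau\,y}{\sqrt{1+\tau a}},\qquad
t(a,b):=\frac12\log\frac{1+\tau b}{1+\tau a}.
$$
Then $\Phi_a(B_a)$ is the OU process from $x$ at time $t(0,a)$. By
\eqref{kernel},
$$
\Theta^b(y,a):=\Theta^\mu_{t(a,b)}(\Phi_a(y))
=\int\kk_{b-a}(y-y')\,dm_b(y'),
$$
where $m_b:=((1+\tau b)/\tau)^{(N-k)/2}(\Phi_b^{-1})_\#(\mu/G_N)$. We
call $(m_b)$ the \emph{local family of $\mu$ at $(x,\tau)$}. We have
$\Theta^b\leq M$, and $(b-a)^{-k/2}\Theta^b$ is caloric. Hence
\eqref{gradient} gives $(b-a)^{d/2}|\nabla^d\Theta^b|\leq C$, that is,
$\ell_t^d|\nabla^d\Theta_t^\mu|\leq C$. Notice also that
$$
J^b(y,a):=\bigl(\Theta^b,\sqrt{b-a}\,\nabla\Theta^b,(b-a)\nabla^2\Theta^b\bigr)(y,a)
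=J^\mu_{t(a,b)}(\Phi_a(y)).
$$

The \emph{slices} of the family are the measures
$\mu_b^{y,a}:=\kk_{b-a}(y-\cdot)\,m_b$ and $\mu_b:=\mu_b^{0,0}$. The
map $\Phi_b$ sends $\mu_b^{y,a}$ to $K_{t(a,b)}(\Phi_a(y),\cdot)$.
Moving the origin to $(y,a)$ and taking $s$ as the unit of time
produces the local family at $(\Phi_a(y),\tau s/(1+\tau a))$. The
identity
$\kk_a(y)\kk_{b-a}(y'-y)=\kk_b(y')\kk_{a(b-a)/b}(y-ay'/b)$ and the bound
$\Theta^a\leq M$ give
\begin{equation}\label{domination}
\int\mu_b^{y,a}\,d\mu_a(y)\leq M\mu_b.
\end{equation}
For $\nu=\mu_b$ the function $h$ of Lemma~\ref{ltrace} is
$(b/(b-a))^{k/2}\Theta^b$. So, for caloric $f$ and $p$ as in that lemma,
\begin{equation}\label{trace}
\|f(\cdot,b)-f(0,0)\|_{L^p(\mu_b)}\leq C\sqrt b\,\|\nabla f(b)\|_p.
\end{equation}

The \emph{blow-up} of $\mu$ at $(x,\tau)$ is the measure
$\lambda_{x,\tau}:=(2\pi)^{-k/2}\mu_1=G_Nm_1$. It is built from a
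single slice. In view of obstacle (iii), it is not obvious that it
retains the behaviour of $\mu$ at small scales, uniformly in $N$. The
next lemma shows that it does.

\begin{lemma}\label{lblow}
The measures $\lambda_{x,\tau}$ are regular. For $t,\tau\leq1$ put
$\hat t:=\log\frac{1+\tau}{1+\tau e^{-t}}$, so that
$\tau t/5\leq\hat t\leq\tau t$. Then, for all $\tau,t_*\leq1$,
$$
\iint\sup_{t\leq t_*}\bigl|J_t^{\lambda_{x,\tau}}(\xi)
-J^\mu_{\hat t}(\Phi_1(\xi))\bigr|^2\,d\lambda_{x,\tau}(\xi)\,d\mu(x)
\leq C\sqrt{t_*}\,\mu(\R^N).
$$
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_{x,\tau}$ and $r=e^{-t}$. By \eqref{kernel},
$\Theta_t^\lambda(\xi)=\Theta^1(r\xi,r^2)\leq M$, and
$J_t^\lambda(\xi)=J^\mu_{t'}(\Phi_{r^2}(r\xi))$ with $t'=t(r^2,1)$. Put
$x'=\Phi_1(\xi)$ and define $\xi'$ by
$x=(x'+\sqrt\tau\,\xi')/\sqrt{1+\tau}$. A computation gives
$$
\Phi_{r^2}(r\xi)=e^{-s}x'+\sigma_s\xi',\qquad
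\sigma_s^2=\frac{\tau(1-r)^2}{(1+\tau)(1+\tau r^2)}\leq t\,\ell_{t'}^2,
\qquad s=\hat t-t'.
$$
So, for fixed $x'$, the quantity $J_t^\lambda(\xi)$ is a
$C\sqrt t$-Lipschitz function of $\xi'$. Its Gaussian mean is
$T_sJ^\mu_{t'}(x')=J^\mu_{\hat t}(x')+O(t)$, because
$T_s\nabla^du_{t'}=e^{ds}\nabla^du_{\hat t}$ and $s\leq Ctt'$. By the
symmetry of $K$, we may integrate first in $\xi'$ against the blow-up at
$(x',\tau)$, and then in $x'$ against $\mu$. Let $D(t)$ be the
difference in the statement. Applying \eqref{trace} to the caloric
extension of the above function of $\xi'$, we get
$\iint|D(t)|^2\leq Ct\,\mu(\R^N)$.

By \eqref{dt}, used for $\lambda$ and for $\mu$, we also have
$\iint|tD'(t)|^2\leq C\mu(\R^N)$. It remains to integrate the inequality
$\sup_I|D|^2\leq|I|^{-1}\int_I|D|^2+2\int_I|D||D'|$ and to sum over the
intervals $I=[2^{-i-1}t_*,2^{-i}t_*]$.
\end{proof}

\subsection{Projections and the cone condition}

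Let $\R^N=Y\oplus F$ with $\dim F=j$. Given a local family and a bounded
function $\psi\geq0$ vanishing for $|z|$ large, set
$$
U^b[\psi](w,a):=\int\kk_{b-a}(w-w')\,\psi(w',z')\,dm_b(w',z').
$$
The same integral with the weight $e^{-|z-z'|^2/2(b-a)}$ in place of
$\psi$ is $\Theta^b((w,z),a)$. The function
$(b-a)^{(j-k)/2}U^b[\psi]$ is caloric. Covering a ball of $F$ with balls
of radius $\sqrt s$, we get
\begin{equation}\label{slab}
U^b[\chi_{\{|z|\leq\rho\}}](\cdot,b-s)\leq C_j(1+\rho^2/s)^{j/2}.
\end{equation}

Assume now that $j=k$. For a Borel set $A$ on which $z$ is bounded, put
$$
\nu_A:=\pi_\#\bigl(\chi_A\,\mu/G_k(z)\bigr),\qquad
U_t[A]\,\gamma_Y:=T_t^*\nu_A.
$$
The two notions of projected density agree, and $\nu_A$ can be recovered
by integrating along $F$:
\begin{equation}\label{agree}
U^b[\chi_A\circ\Phi_b](w,a)=U_{t(a,b)}[A](\pi\Phi_a(w)),
\end{equation}
\begin{equation}\label{fibre}
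U_t[A](w)=(2\pi\ell_t^2)^{-k/2}\int_FK_t((w,z),A)\,dz.
\end{equation}

\begin{lemma}\label{lcone}
There exist $\Lambda\geq1$ and $\delta_0>0$, depending only on $k$ and
$M$, with the following properties.
\begin{itemize}
\item[(a)] If $\ell_t=\Lambda|h|$ and $|J^\mu_t-e_Q|\leq2\delta_0$ at
both $x$ and $x+h$, then $|Qh|\leq|h|/2$.
\item[(b)] Let $0<2s\leq t_0\leq1$ and $A\subset\{|z-z_0|\leq\rho\}$,
with $8\Lambda\rho\leq\ell_{t_0}$. If $|J^\mu_t-e_Q|\leq\delta_0$ on
$A$ for all $t\in[2s,t_0]$, then $U_s[A]\leq C$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $C_0\geq1$ bound $\ell_t^3|\nabla^3\Theta^\mu_t|$. Taylor's
formula for $\nabla\Theta^\mu_t$ gives
$|Qh|\leq(6\delta_0\Lambda+C_0/\Lambda)|h|$. Take $\Lambda=4C_0$ and
$\delta_0=1/(24\Lambda)$.

(b) Fix $w$ and put $f(z)=K_s((w,z),A)\leq M$. This is a mixture of
Gaussians of width $\ell_s$ centered within distance $3\rho$ of
$e^sz_0$. So at least half of its integral comes from the closed ball
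$D$ with center $e^sz_0$ and radius $3\rho+C_k\ell_s$. By \eqref{fibre}
we may assume $\rho\geq C_k\ell_s$, so that $D$ has diameter at most
$8\rho$.

Let $\bar z$ maximize $f$ in $D$, and let $z\in D$ with
$R:=|z-\bar z|/\ell_s$ larger than a suitable constant. Consider the
local family at $((w,z),\ell_s^2)$, and put $b=\Lambda^2R^2$ and
$t=t(0,b)$. Then $\ell_t=\Lambda|z-\bar z|$ and $3s\leq t\leq t_0$. By
\eqref{trace} with $p=k+2$,
$$
\int|J^b(y,1)-J^b(0,0)|^p\,d\mu_1(y)\leq CR^{-p}.
$$
The set $\Phi_1^{-1}(A)$ has $\mu_1$-measure $f(z)$, and on it
$|J^b(y,1)-e_Q|\leq\delta_0$. Hence $f(z)>C(\delta_0R)^{-p}$ would
imply $|J^\mu_t(w,z)-e_Q|\leq2\delta_0$. The same would hold at
$\bar z$, contradicting (a). Thus $f(z)\leq C(1+R)^{-k-2}$ in $D$, and
\eqref{fibre} gives the result.
\end{proof}

\section{Existence of flat blow-ups}\label{sflat}

Let $k$ be an integer and let $\lambda_n$ be regular measures in
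$\R^{N_n}=Y_n\oplus F_n$, with $\dim F_n=k$. We say that $(\lambda_n)$
is \emph{asymptotically flat} if
\begin{equation}\label{flat}
\int|z|^2\,d\lambda_n\to0,\qquad
\bigl\|U_t[\{|z|\leq1\}]-1\bigr\|_{L^1(\gamma_{Y_n})}\to0
\quad\forall t>0,
\end{equation}
where $U_t$ is computed from $\lambda_n$.

\begin{proposition}\label{pflat}
Let $k>0$ be real and let $\mu^{(n)}$ be regular measures in
$\R^{N_n}$, with masses bounded away from $0$. Assume that
$$
\int\sup_{n^{-4}\leq t\leq1/n}|\Theta_t^{\mu^{(n)}}-1|\,d\mu^{(n)}\to0.
$$
Then $k$ is an integer. Moreover, along a subsequence, there exist
$\tau_n\in[n^{-3},1/n]$ and sets $A_n$ with $\inf_n\mu^{(n)}(A_n)>0$
such that, for any choice of $x_n\in A_n$, the blow-ups of $\mu^{(n)}$
at $(x_n,\tau_n)$ are asymptotically flat for suitable splittings.
\end{proposition}
\begin{proof}
We pass to subsequences without relabelling. Say that an integer
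$j\geq0$ is \emph{attained} if there exist scales with $n\tau_n\to0$ and
$n^3\tau_n\to\infty$, sets $A_n$ with $\inf_n\mu^{(n)}(A_n)>0$, and
Borel fields $Q=Q_n(x)$ of projections of rank $j$, such that
\begin{equation}\label{attained}
\Bigl\langle\int|Qy|^2\,d\mu_b(y)\Bigr\rangle\to0
\qquad\text{for all rational $b>0$.}
\end{equation}
Here $\mu_b$ is the slice of the local family at $(x,\tau_n)$, and
$\langle\cdot\rangle$ denotes integration in $x\in A_n$ against
$\mu^{(n)}$. Clearly $0$ is attained. Below, ``on the slice $a$'' means
in measure with respect to $d\mu_a(y)\,d\mu^{(n)}(x)$, $x\in A_n$, and
all times are rational.

\smallskip\noindent\emph{Step 1: an attained $j$ is at most $k$.}
Choose $\rho_n\to0$ so slowly that
$\langle\mu_b(|Qy|>\rho_n)\rangle\to0$ for all $b$, and put
$U^b=U^b[\chi_{\{|z|\leq\rho_n\}}]$. For fixed $a<b$ we have
$U^b(\cdot,a)\leq e^{\rho_n^2/2(b-a)}M\leq2M$ when $n$ is large. The
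assumption and the symmetry of $K$ give $\Theta^b(\cdot,a)\to1$ on the
slice $a$. By \eqref{domination}, the region $\{|z'|>\rho_n\}$ gives a
vanishing contribution to $\Theta^b(\cdot,a)$. Therefore
\begin{equation}\label{equation}
U^b(\cdot,a)\to1\ \text{ on the slice $a$},\qquad
U^b(0,0)\to1\ \text{ in measure on $A_n$.}
\end{equation}
Since $\E\,U^1(B_a,a)=(1-a)^{(k-j)/2}U^1(0,0)$, we get
$(1-a)^{(k-j)/2}\leq2M$ for all $a<1$. Hence $j\leq k$.

From now on $j$ is the largest attained integer. We set
$f_d:=(b-a)^{(j-k)/2}\nabla^dU^b$. These functions are caloric and, for
fixed $b-a$, bounded uniformly in $n$.

\smallskip\noindent\emph{Step 2: $f_d\to0$ on the slice $a$, for all
$d\geq1$ and $0<a<b$.}
Suppose that $d$ is the least order for which this fails. Then, for
some $a<b$ and $c>0$, the linear map $\mathsf L:=f_d(y,a)=\nabla
f_{d-1}(y,a)$ satisfies $|\mathsf L|\geq c$ on a set of pairs $(x,y)$ of
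measure at least $c$. Notice that $\mathsf LQ=0$. On each slice $a'$
the function $f_{d-1}$ converges to a constant, which is a smooth
function of $a'$: it is $(b-a')^{(j-k)/2}$ if $d=1$, by
\eqref{equation}, and $0$ otherwise.

The gradient of the caloric function
$$
(y',a')\mapsto f_{d-1}(y',a')-f_{d-1}(y,a)-\mathsf L(y'-y),
$$
evaluated at $(y+B_s,a+s)$, has $L^p$ norm at most $C\sqrt s$ for small
$s$, since $f_{d+1}$ is bounded. By \eqref{trace}, centered at $(y,a)$,
the function has norm at most $Cs$ in $L^2(\mu_{a+s}^{y,a})$. Using
\eqref{domination} and \eqref{attained} we deduce
$$
\limsup_{n\to\infty}\Bigl\langle\iint
\bigl(|\mathsf L(y'-y)|^2+|Q(y'-y)|^2\bigr)\,
d\mu_{a+s}^{y,a}(y')\,d\mu_a(y)\Bigr\rangle\leq Cs^2,
$$
with $C$ depending on $d$ and $b-a$.

Let $s_n\to0$ slowly, and let $\mu'_{b'}$ be the slices of the local
family at $x'=\Phi_a(y)$ with scale $\tau_n'=\tau_ns_n/(1+\tau_na)$. We
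can ensure that $n^3\tau_n'\to\infty$ and that, on the slice $a$,
$$
\mu'_1(\R^{N_n})\to1,\qquad
\int\bigl(|\mathsf Lv|^2+|Qv|^2\bigr)\,d\mu'_{b'}(v)\to0
\quad\text{for all rational $b'$.}
$$
Now apply \eqref{trace} to the caloric function
$(v,a')\mapsto|\mathsf Lv|^2-a'|\mathsf L|^2$, whose gradient is
$2\mathsf L^*\mathsf Lv$. We obtain
$$
\Bigl|\int\bigl(|\mathsf Lv|^2-|\mathsf L|^2\bigr)\,d\mu'_1(v)\Bigr|
\leq C\|\mathsf L\|_{\rm op}|\mathsf L|.
$$
So the \emph{operator} norm of $\mathsf L$ is at least some $c'>0$ on a
set of pairs of measure at least $c/2$. There, a top singular vector $e$
of $\mathsf L$ satisfies $Qe=0$ and $c'|e\cdot v|\leq|\mathsf Lv|$.

Discarding a small set of pairs, we may assume that the above
convergences are uniform. By the symmetry of $K$, the points $x'$ coming
from the remaining pairs fill a set of $\mu^{(n)}$-measure at least
$c/(4M)$. At each of them the projection $Q+e\otimes e$, of rank $j+1$,
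makes the integrals in \eqref{attained} uniformly small. A Borel choice
can be made within a countable dense set of projections. Hence $j+1$ is
attained, a contradiction.

\smallskip\noindent\emph{Step 3: conclusion.}
Take $b=1$. By \eqref{trace}, the function $f_d(\cdot,a)$ is within
$C\sqrt a$ of $f_d(0,0)$ in $L^2(\mu_a)$. So Step 2 gives $f_d(0,0)\to0$
in measure on $A_n$ for all $d\geq1$. By \eqref{hermite},
\eqref{equation} and boundedness,
\begin{equation}\label{constant}
\langle\|f_0(a)-1\|_p\rangle\to0\qquad\text{for all $a<1$ and $p<\infty$.}
\end{equation}
Then \eqref{gradient} and \eqref{trace} show that $f_0\to1$ on the slice
$a$, whereas \eqref{equation} says that the limit is
$(1-a)^{(j-k)/2}$. Therefore $k=j$.

For the blow-up we have
$U_t[\{|z|\leq\rho_n\}](w)=U^1(e^{-t}w,e^{-2t})$. So \eqref{attained} and
\eqref{constant} say that \eqref{flat} holds in measure on $A_n$. The
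norm in \eqref{flat} is monotone in $t$, and a diagonal argument gives
smaller sets $A_n$ on which the convergence is uniform.
\end{proof}

\section{Persistence of flatness}\label{spersist}

In this section $k$ is an integer. Our goal is the following result.

\begin{proposition}\label{ppersist}
Let $(\lambda_n)$ be asymptotically flat and let $\omega_n\to0$. Assume
that, for every $\eps>0$,
\begin{equation}\label{uniform}
\lim_{t_*\downarrow0}\limsup_{n\to\infty}
\lambda_n\Bigl(\Bigl\{\sup_{\eps\omega_n\leq t\leq t_*}
|\Theta_t^{\lambda_n}-1|>\eps\Bigr\}\Bigr)=0.
\end{equation}
Then for every $\delta>0$ there exists $t_0>0$ such that
$$
\limsup_{n\to\infty}\lambda_n\Bigl(\Bigl\{\sup_{\omega_n\leq t\leq t_0}
|J_t^{\lambda_n}-e_{Q_n}|>\delta\Bigr\}\Bigr)\leq\delta.
$$
\end{proposition}

\subsection{The estimate at one scale}

Given a splitting with $\dim F=k$, the \emph{excess} of a local family
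at time $b$ is
$$
\exc(b):=\bigl\|U^b[\chi_{\{|z|^2\leq b\}}](b/3)-1\bigr\|_2
+\int\min\{1,|z|^2/b\}\,d\mu_b.
$$
We write $\exc(x,\tau)$ for the excess at time $1$ of the family at
$(x,\tau)$. By scaling, $\exc(b)=\exc(x,b\tau)$. The essential point in
the next lemma is that the exponent $11/10$ in (b) exceeds $1$.

\begin{lemma}\label{lscale}
There is a constant $L=L(k)$, a power of $2$, with the following
property. Let $\delta>0$, let $\eta$ be small in terms of $k,M,\delta$,
and put $\eps=e^{-1/\eta}$ and $\zeta=\eta^{99/100}$. Consider a local
family with $\exc(L)\leq\eta$. Assume that there are Borel sets
$\mathcal B_a$, $0\leq a\leq1$, with $0\notin\mathcal B_0$,
$\mu_a(\mathcal B_a)\leq\eps$ for $a>0$, and
$$
|\Theta^b(y,a)-1|\leq\eps\qquad
\text{whenever $y\notin\mathcal B_a$ and $a+\eta\leq b\leq L$.}
$$
Set $U^b:=U^b[\chi_{\{|z|^2\leq\zeta\}}]$ and $\varphi:=U^1-1$. Then:
\begin{itemize}
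\item[(a)] $|J^b(0,0)-e_Q|\leq\delta$ for all $b\in[1/2,1]$;
\item[(b)] $\PP(\varphi(B_a,a)<-\eta^{11/10})\leq\eta^{52}$ for all
$a\leq15/16$;
\item[(c)] if $\exc(1)>\eta$, then
$\PP(\varphi(B_a,a)>\eta/10)\geq\eta^{1/20}$ for all $a\in[1/3,1/2]$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $p=k+520$, $A=8p$ and $p'=250A$, and take $L\geq6000p'$. We denote
by $o(1)$ quantities that tend to $0$ with $\eta$, uniformly in all
data other than $k$ and $M$.

\smallskip\noindent\emph{Step 1: height bound.} We claim that
\begin{equation}\label{height}
\mu_a(\{|z|^2>\zeta\})\leq\eta^{2A}\qquad\forall a\in(0,1].
\end{equation}
Consider the caloric functions
\begin{gather*}
f_1=U^L[\chi_{\{|z|^2\leq L\}}]-1,\qquad
f_2=U^L[|z|^2\chi_{\{|z|^2\leq L\}}],\\
f_3(y,a)=(L-a)^{-k/2}\mu_L^{y,a}(\{|z|^2>L\}).
\end{gather*}
At time $L/3$ they are bounded by $C$. Their $L^1$ norms at that time
are at most $C\eta$, because $\exc(L)\leq\eta$ and $f_2,f_3\geq0$. By
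\eqref{nelson} with $q=1.001$ we get
$\|f_i(2)\|_{p'}\leq C\eta^{0.999}$. By \eqref{gradient} and
\eqref{trace}, the same bound holds for $f_i(\cdot,a)$ in
$L^{p'}(\mu_a)$, for $a\leq1$.

Now let $y=(w,z)\notin\mathcal B_a$. We have
$$
e^{-|z-z'|^2/2(L-a)}\leq1-c\min\{1,|z-z'|^2\}
\leq1-\frac c2\min\{1,|z|^2\}+c|z'|^2.
$$
Integrating this inequality in the definition of $\Theta^L$, we get
$$
1-\eps\leq\Theta^L(y,a)\leq
(1+f_1)\Bigl(1-\frac c2\min\{1,|z|^2\}\Bigr)+cf_2+Cf_3.
$$
Hence $\min\{1,|z|^2\}\leq C(\eps+|f_1|+f_2+f_3)$. Chebyshev's
inequality bounds the left hand side of \eqref{height} by
$\eps+C\eta^{0.009p'}$, which proves the claim.

\smallskip\noindent\emph{Step 2: the projected equation.}
Let $\nu_a:=\pi_\#(e^{|z|^2/2a}\chi_{\{|z|^2\leq\zeta\}}\mu_a)$. The
density of the bridge measure $\PP_{\nu_a}$ on $[0,a]$ is $U^a$, and by
\eqref{slab}
\begin{equation}\label{Ubound}
U^a(\cdot,a-s)\leq C(1+\zeta/s)^{k/2}.
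\end{equation}
Let $a+\zeta\leq b\leq1$ and $|z|^2\leq\zeta$. Then
\begin{equation}\label{sandwich}
e^{-2\zeta/(b-a)}U^b(w,a)\leq\Theta^b(y,a)
\leq U^b(w,a)+\mu_b^{y,a}(\{|z'|^2>\zeta\}).
\end{equation}
By \eqref{domination} and \eqref{height}, the last term has
$\mu_a$-integral at most $M\eta^{2A}$. So, if $a\geq\zeta$, the set
$$
\mathcal E_{a,b}:=\Bigl\{w:\ U^b(w,a)-1\notin
\Bigl[-\eta^2,\frac{C\zeta}{b-a}\Bigr]\Bigr\}
$$
satisfies $\nu_a(\mathcal E_{a,b})\leq\eta^A$. At the origin,
\eqref{sandwich} gives $U^b(0,0)\geq1-\eta^2$ for $b\geq\zeta$.

Define
$$
q(t):=\sup_{t\leq b\leq1}\E\bigl[\bigl(\tfrac34-U^b(B_{b-t},b-t)\bigr)_+^2\bigr]
$$
for $t\leq1$, and $q(t)=0$ for $t>1$. For $a_0<a$, let
$\mathcal G(a_0,a,b)$ be the event that $U^a(B_{a_0},a_0)\geq1/2$ and
that $\mathcal E_{a,b}$ contributes at most $1/4$ to the integral
defining $U^a(B_{a_0},a_0)$. This contribution has mean
$\nu_a(\mathcal E_{a,b})$, so that
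\begin{equation}\label{goodevent}
\PP(\mathcal G(a_0,a,b)^c)\leq16\,q(a-a_0)+4\eta^A.
\end{equation}
If $a_0=0$ the event is certain.

\smallskip\noindent\emph{Step 3: the projected slices have almost no
holes.} We claim that
\begin{equation}\label{noholes}
q(\sqrt\eta)\leq C\eta^{A/4}.
\end{equation}
Fix $\eta^{3/4}\leq t\leq b\leq1$. Put $l=\min\{b,4t\}$, $a_0=b-l$ and
$a=b-l/2$, and condition on a value of $B_{a_0}$ in
$\mathcal G:=\mathcal G(a_0,a,b)$. Let $\PP'$ be the measure on bridges
from $(B_{a_0},a_0)$ to the slice $a$ which has density $U^a$. It gives
mass at least $1/4$ to $\{B_a\notin\mathcal E_{a,b}\}$.

Up to time $a$ we have $|\nabla U^b|\leq C/\sqrt l$. By
\eqref{Ubound}, Lemma~\ref{ltrace} applies with $r=\zeta$, and shows that
the event
$$
|U^b(B_{a-\zeta},a-\zeta)-1|\leq C\sqrt{\zeta/l}
$$
has $\PP'$-measure at least $1/8$. Since $U^a(\cdot,a-\zeta)\leq C$, it
has conditional $\PP$-probability at least $1/C$. Now $\zeta/l=o(1)$,
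so Lemma~\ref{luc}, with $l$ as the unit of time, yields
\begin{equation}\label{soft}
\E\bigl[|U^b(B_{b-l/8},b-l/8)-1|^2\mid B_{a_0}\bigr]=o(1)
\qquad\text{on $\mathcal G$.}
\end{equation}

In particular $g:=(3/4-U^b(B_{b-t/2},b-t/2))_+$ vanishes with
conditional probability $1-o(1)$. By Jensen's inequality,
$(3/4-U^b(B_{b-t},b-t))_+\leq\E[g\mid B_{b-t}]$. Since
$l-t\leq\frac67(l-t/2)$, we can apply \eqref{smallset} conditionally on
$B_{a_0}$. On $\mathcal G^c$ we use \eqref{goodevent}, noting that
$a-a_0=2t$ unless $a_0=0$. The result is
$$
q(t)\leq o(1)\,q(t/2)+16\,q(2t)+4\eta^A
\qquad\forall t\in[\eta^{3/4},1].
$$
Hence $q_*:=\sup_{t\geq\eta^{3/4}}t^Aq(t)$ satisfies
$$
q_*\leq o(1)\,2^A(q_*+\eta^{3A/4})+2^{4-A}q_*+4\eta^A.
$$
So $q_*\leq C\eta^{3A/4}$, which gives \eqref{noholes}.

\smallskip\noindent\emph{Step 4: proof of (b).}
Let $a_i=15/16+i/200$ for $0\leq i\leq5$, and $I=[-\eta^2,C\zeta]$. For
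$i\leq4$ put $a=a_i+\sqrt\eta$ and $\mathcal G=\mathcal G(a_i,a,1)$.
Outside $\mathcal E_{a,1}$ we have $\varphi(\cdot,a)\in I$. On
$\mathcal G$, the law of $B_{a_i}$ under the restriction of
$\PP_{\nu_a}$ to $\{B_a\notin\mathcal E_{a,1}\}$ has density at least
$1/4$ with respect to its law under $\PP$. Therefore
\begin{align*}
\E\bigl[{\rm dist}(\varphi(B_{a_i},a_i),I)^p;\mathcal G\bigr]
&\leq4\,\E_{\nu_a}|\varphi(B_a,a)-\varphi(B_{a_i},a_i)|^p\\
&\leq C\eta^{p/4}\|\varphi(a_{i+1})\|_p^p,
\end{align*}
by Lemma~\ref{ltrace} with $r=\sqrt\eta$ and by \eqref{gradient}.
Moreover $\PP(\mathcal G^c)\leq C\eta^{2p}$ by \eqref{goodevent} and
\eqref{noholes}, and $\varphi$ is bounded up to time $a_5$. We obtain
$$
\|{\rm dist}(\varphi(a_i),I)\|_p\leq C\eta^{1/4}\|\varphi(a_{i+1})\|_p+C\eta^2.
$$
Using this for $i=4,3,2,1$ gives the first bound below, and using it once
more for $i=0$ gives the second:
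\begin{equation}\label{twobounds}
\|\varphi(a_1)\|_p\leq C\zeta,\qquad
\|\varphi_-(15/16)\|_p\leq C\eta^{1/4}\zeta\leq\eta^{6/5}.
\end{equation}
Both norms are nondecreasing in time. Since $p\geq520$, Chebyshev's
inequality proves (b).

\smallskip\noindent\emph{Step 5: proof of (a) and (c).}
Let $b\in[1/2,1]$ and $a=7b/8$. By \eqref{height}, the function
$\Theta^b((w,z),a)$ differs from $U^b(w,a)e^{-|z|^2/2(b-a)}$ by $o(1)$
in the $L^2$ norm of the law of $B_a$. By \eqref{soft} with $l=b$ we may
replace $U^b$ by $1$. Then \eqref{hermite} gives $J^b(0,0)=e_Q+o(1)$,
which is (a).

For (c), observe that
$$
\int_{\{|z|^2\leq\zeta\}}|z|^2\,d\mu_1
\leq2\bigl(U^1(0,0)-\mu_1(\{|z|^2\leq\zeta\})\bigr)
\leq2\varphi(0,0)+\eta^2.
$$
Together with \eqref{height}, this gives
$\exc(1)\leq3\|\varphi(1/3)\|_2+C\eta^2$. So, if $\exc(1)>\eta$ and
$a\in[1/3,1/2]$, then \eqref{twobounds} implies
$\|\varphi_+(a)\|_2\geq\eta/5$ and $\|\varphi(a)\|_4\leq C\zeta$. By the
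Paley-Zygmund inequality,
$\PP(\varphi(B_a,a)>\eta/10)\geq c(\eta/\zeta)^4\geq\eta^{1/20}$.
\end{proof}

\subsection{Summing over scales}

\begin{proof}[Proof of Proposition~\ref{ppersist}]
We may assume $\delta\leq\delta_0$. Fix $\eta$ small, and put
$\eps=e^{-1/\eta}$ and $\kappa=\eta^{11/10}$. We take $n$ large and drop
it from the notation. We write $U_t=U_t[\{|z|\leq1\}]$.

\smallskip\noindent\emph{Step 1: the surviving points.}
By \eqref{uniform} we can fix $\tau_0\leq1/(4L)$, independent of $n$,
such that
$$
\mathcal B:=\Bigl\{\sup_{\eps\omega_n\leq t\leq L\tau_0}|\Theta^\lambda_t-1|>\eps\Bigr\}
$$
has measure at most $\eps^3$. Choose $\rho_n\to0$ with
$\lambda(\{|z|>\rho_n\})\to0$. Let $E$ be the set of points
$x\notin\mathcal B$ with $|z|\leq\rho_n$ and
$\sup_tK_t(x,\mathcal B)\leq\eps$. By Lemma~\ref{ldiff},
$\lambda(E^c)\leq C\eps$. Put $\tau_j=2^{-j}\tau_0$, let $m$ be the
first index with $\tau_m\leq\omega_n$, and define
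$$
A_j:=\{x\in E:\ \exc(x,\tau_i)\leq\eta\ \text{ for }-\log_2L\leq i\leq j\},
\qquad 0\leq j\leq m.
$$

For fixed $\tau\leq1/4$ we have $\exc(\cdot,\tau)\to0$ in
$\lambda$-measure. Indeed, the second term of the excess has integral at
most $C\tau^{-1}\int|z|^2\,d\lambda$, by the symmetry of $K$. For the
first term, let $x$ lie in $\{|z|\leq\rho_n\}$. By \eqref{agree}, the
function appearing in it lies between $U_t[\{|z|\leq\rho_n\}]$ and
$U_t$, for a fixed $t$. By \eqref{slab} and \eqref{flat} both functions
are bounded and tend to $1$ in $L^1(\gamma_Y)$. After integration in
$x$, the point where they are evaluated has a bounded density, again by
\eqref{slab}. It follows that $\lambda(A_0^c)\leq C\eps$.

If $x\in A_{j-1}$, $1\leq j\leq m$, then Lemma~\ref{lscale} applies to
the family at $(x,\tau_i)$ for all $0\leq i\leq j$, with
$\mathcal B_a=\Phi_a^{-1}(\mathcal B)$. Part (a) of that lemma gives
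\begin{equation}\label{controlled}
|J^\lambda_t(x)-e_Q|\leq\delta\qquad
\text{whenever $x\in A_{j-1}$ and $\tau_j/2\leq\ell_t^2\leq\tau_0$.}
\end{equation}
So the proposition, with $t_0=\tau_0/4$ and $\eta$ small enough, will
follow from
\begin{equation}\label{goal}
\lambda(A_0\setminus A_m)\leq C\eta^{1/20}.
\end{equation}
For $j\geq1$ put $t_j=\frac14\log(1+\tau_j)$, so that
$\frac12t_j\leq t_{j+1}\leq\frac35t_j$. By \eqref{controlled} and
Lemma~\ref{lcone}(b),
\begin{equation}\label{bounded}
U_s[A_{j-1}]\leq C\qquad\forall s\in[t_j,2t_j].
\end{equation}
(If $2s>t_0$ this follows directly from \eqref{slab}.)

Let $W$ be the OU process in $Y$, and let $\PP_x$ be its law when
$W_0=\pi x$. In the family at $(x,\tau_j)$, time $1$ corresponds to the
OU time $2t_j$. The OU time $t_j$ corresponds to some $a\in[1/3,1/2]$,
and the OU times up to $2t_j-t_j/8$ correspond to $a\leq15/16$. By
\eqref{agree}, $U_t$ dominates the function $1+\varphi$ of
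Lemma~\ref{lscale} at the corresponding points. Hence
\begin{align}
\PP_x\bigl(U_s(W_{2t_j-s})<1-\kappa\bigr)&\leq\eta^{52}
&&\text{for $x\in A_{j-1}$, $s\in[t_j/8,t_j/4]$,}\label{down}\\
\PP_x\bigl(U_{t_j}(W_{t_j})>1+\eta/10\bigr)&\geq\eta^{1/20}
&&\text{for $x\in A_{j-1}\setminus A_j$.}\label{up}
\end{align}

\smallskip\noindent\emph{Step 2: the negative parts are summable.}
Put $r_t=(1-\kappa-U_t)_+\leq1$. Since
$\frac d{dt}\int r_t^2\,d\gamma_Y=-2\int|\nabla r_t|^2\,d\gamma_Y$, we
have $\int_0^\infty\!\int|\nabla r_t|^2\,d\gamma_Y\,dt\leq1$.

Let $x\in A_{j-1}$ and $s\in[t_j/8,t_j/4]$. Then
$r_{t_{j+1}}\leq T_{t_{j+1}-s}r_s$. The ratio of the Brownian times
corresponding to $2t_j-t_{j+1}$ and $2t_j-s$ is at most $6/7$. So
\eqref{smallset} and \eqref{down} give the first inequality in
$$
T_{2t_j-t_{j+1}}(r_{t_{j+1}}^2)(\pi x)\leq\eta^4\,T_{2t_j-s}(r_s^2)(\pi x)
\leq C\eta^4t_j\,T_{2t_j-s}(|\nabla r_s|^2)(\pi x).
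$$
The second one is the Gaussian Poincar\'e inequality for a function
which vanishes with probability at least $1/2$. We average in $s$,
integrate against $\nu_{A_{j-1}}$ and use \eqref{bounded}. Since the
intervals $[t_j/8,t_j/4]$ have bounded overlap, we get
\begin{equation}\label{carleson}
\sum_{j=1}^{m-1}\int T_{2t_j-t_{j+1}}(r_{t_{j+1}}^2)\,d\nu_{A_{j-1}}
\leq C\eta^4\int_0^\infty\!\!\int|\nabla r_s|^2\,d\gamma_Y\,ds\leq C\eta^4.
\end{equation}

\smallskip\noindent\emph{Step 3: the martingale.}
Let $\E$ now denote expectation for the stationary process $W$. The
$\sigma$-algebras $\mathcal F_j=\sigma(W_s:\ s\geq t_j)$ increase with
$j$, and
$$
Z_j:=U_{t_j}(W_{t_j})-1,\qquad 1\leq j\leq m,
$$
is a martingale, by reversibility. By \eqref{flat} we may assume
$\E|Z_1|\leq\eta^2$. Put $V_j:=U_{t_j}[A_{j-1}](W_{t_j})\leq1+Z_j$. This
is the density on $\mathcal F_j$ of the process with initial
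distribution $\nu_{A_{j-1}}$. Define the stopping time
$$
\iota:=\min\{1\leq j\leq m:\ Z_j>\eta/10\ \text{ or }\ V_j<\eta^{1/10}\},
$$
with $\min\emptyset=\infty$.

On $\{\iota>j\}$ we have $V_j\geq\eta^{1/10}$. Moreover
$(Z_{j+1})_-\leq2\kappa+\kappa^{-1}r_{t_{j+1}}^2(W_{t_{j+1}})$, and
$\E[V_j\,r_{t_{j+1}}^2(W_{t_{j+1}})]$ is the $j$-th term in
\eqref{carleson}. Therefore
$$
\E(Z_{\iota\wedge m})_-\leq\eta^2+2\kappa+C\kappa^{-1}\eta^{-1/10}\eta^4.
$$
By optional stopping, $\E(Z_{\iota\wedge m})_+\leq3\kappa$. Considering
separately the two reasons for stopping, we find
$$
\E[V_\iota;\iota\leq m]\leq\eta^{1/10}+
\Bigl(1+\frac{10}\eta\Bigr)\E(Z_{\iota\wedge m})_+\leq C\eta^{1/10}.
$$
On the other hand, \eqref{up} gives $\PP_x(\iota\leq j)\geq\eta^{1/20}$
for $x\in A_{j-1}\setminus A_j$. Since $G_k\leq1$, we conclude that
$$
\eta^{1/20}\lambda(A_0\setminus A_m)
\leq\sum_{i=1}^m\int_{A_{i-1}}\PP_x(\iota=i)\,\frac{d\lambda(x)}{G_k(z)}
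=\E[V_\iota;\iota\leq m]\leq C\eta^{1/10}.
$$
This is \eqref{goal}.
\end{proof}

\section{Representation of the measure}

We return to the Wiener space and prove Theorem~\ref{tmain}. Let
$\mathcal Q$ be a countable dense set of projections of rank $k$ in $H$,
each with range in some $\R^N$. If $k$ is not an integer, $\mathcal Q$
is empty.

\begin{proposition}\label{pkey}
Let $\mu\neq0$ be regular, with $\Theta_t^\mu\to1$ $\mu$-a.e. Then $k$
is an integer, and for every $\delta>0$ there exist $Q\in\mathcal Q$ and
$t_0>0$ such that
$$
\mu\bigl(\{x:\ |J_t^\mu(x)-e_Q|\leq\delta\ \text{ for all $t\leq t_0$}\}\bigr)>0.
$$
\end{proposition}
\begin{proof}
Suppose that all these sets are negligible. Let $C_n(\omega)$ be the set
of points $x$ for which some $Q\in\mathcal Q$ satisfies
$|J_t^\mu(x)-e_Q|\leq\delta/3$ for all $t\in[\omega,n^{-4}]$. Any two
such projections are within $2\delta/3$ of each other. Hence
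$\bigcap_\omega C_n(\omega)$ is negligible, and we can choose
$\omega_n\leq n^{-4}$ with $\mu(C_n(\omega_n))\to0$.

By Lemma~\ref{lapprox} we can then choose $N_n$ so large that
$\mu^{(n)}:=\mu^{N_n}$ has the following property. There exist
$\eps_n\to0$ and sets $\mathcal N_n\subset\R^{N_n}$, with
$\mu^{(n)}(\mathcal N_n)\to0$, such that at every point outside
$\mathcal N_n$
\begin{gather}
|\Theta_t^{\mu^{(n)}}-1|\leq\eps_n\qquad
\text{for all $t\in[\omega_n^2,1/n]$,}\label{n1}\\
\sup_{\omega_n\leq t\leq n^{-4}}|J_t^{\mu^{(n)}}-e_Q|>\frac\delta4\qquad
\text{for every projection $Q$ of rank $k$.}\label{n2}
\end{gather}
Proposition~\ref{pflat} shows that $k$ is an integer, and provides
$\tau_n$ and $A_n$.

Let $D_n(x,t_*)$ be the inner integral in Lemma~\ref{lblow}, for the
measure $\mu^{(n)}$ and the scale $\tau_n$. That lemma bounds the
integral of $\sum_{i\geq0}2^{i/4}D_n(x,2^{-i})$ uniformly in $n$. By the
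symmetry of $K$, the integral of
$\lambda_{x,\tau_n}(\Phi_1^{-1}\mathcal N_n)$ tends to $0$. So we can
pick $x_n\in A_n$ whose blow-ups $\lambda_n$ are asymptotically flat and
satisfy
\begin{equation}\label{transfer}
\lambda_n(\Phi_1^{-1}\mathcal N_n)\to0,\qquad
D_n(x_n,t_*)\leq C't_*^{1/4}\quad\forall t_*\leq1,
\end{equation}
with $C'$ independent of $n$.

Recall that $\tau_nt/5\leq\hat t\leq\tau_nt$ and
$n^{-3}\leq\tau_n\leq1/n$. For fixed $\eps$ and large $n$, the map
$t\mapsto\hat t$ thus sends $[\eps\omega_n,1]$ into $[\omega_n^2,1/n]$.
Hence \eqref{n1} and \eqref{transfer} imply \eqref{uniform}. The masses
of $\lambda_n$ tend to $(2\pi)^{-k/2}$. So, by
Proposition~\ref{ppersist} and \eqref{transfer}, if $t_0$ is small and
$n$ is large there is a point $\xi$ with $\Phi_1(\xi)\notin\mathcal N_n$
and
$$
|J_{\hat t}^{\mu^{(n)}}(\Phi_1(\xi))-e_{Q_n}|\leq\frac\delta4
\qquad\forall t\in[\omega_n,t_0].
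$$
For large $n$ these values of $\hat t$ cover $[\omega_n,n^{-4}]$. This
contradicts \eqref{n2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}]
We begin with a remark. Suppose that
$\mu\res D=f\,\Haus{\infty-k}\res D$ for a Borel subset $D$ of a
Lipschitz graph $\Gamma$. Then
\begin{equation}\label{identify}
\lim_{t\downarrow0}\Theta_t^\mu=f\qquad\text{$\mu$-a.e. in $D$.}
\end{equation}
Indeed, $\mu\res(D\cap\{f\leq i\})$ has a bounded density with respect
to both $\mu$ and $\Haus{\infty-k}\res\Gamma$. So \eqref{identify}
follows by applying Lemma~\ref{ldiff} to these two measures and using
Proposition~\ref{pgraph}. In particular (b) implies (a), with limit
$\theta$.

Assume now (a), and call $\theta$ the limit. We claim that $k$ is an
integer, and that every Borel set $A$ with $\mu(A)>0$ contains a compact
set $D$ of positive measure which lies in a Lipschitz graph and
satisfies $\pi_\#(\mu\res D)\ll\gamma_Y$.

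We may assume that $\theta$ is bounded away from $0$ on $A$. Then
$\mu':=\theta^{-1}\chi_A\mu$ is regular, with a larger $M$, and it has
density $1$ by Lemma~\ref{ldiff}. Apply Proposition~\ref{pkey} to $\mu'$
with $\delta=\delta_0/2$. We find that $k$ is an integer, and we obtain
$Q$, $t_0\leq1$ and a compact set $D\subset A$ of positive measure on
which $|J_t^{\mu'}-e_Q|\leq\delta_0/2$ for all $t\leq t_0$. Shrinking
$D$, we may assume that $D\subset\{|z-z_0|\leq\rho\}$ with
$8\Lambda\rho\leq\ell_{t_0}$. We may also assume that, along a fixed
subsequence, the approximations of Lemma~\ref{lapprox} converge at every
point of $D$, locally uniformly in $t$.

Let $x,x+h\in D$ with $h\in H$. If $|Qh|>|h|/2$, then $|h|\leq4\rho$,
and Lemma~\ref{lcone}(a) applied to $\Pi_Nx$ and $\Pi_Nh$ gives a
contradiction for large $N$. Hence $|Qh|\leq|h|/2$, and so
$|Qh|\leq|\pi h|$. Thus $D$ is the graph of a map $u:\pi(D)\to F$ which
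is $1$-Lipschitz along $H$, and which is continuous because $D$ is
compact. We extend each component of $u$ by McShane's formula
$\inf\{u_i(w')+|w-w'|_H:\ w'\in\pi(D)\}$. This function is lower
semicontinuous, and we replace it by $0$ on the $H$-invariant set where
it is infinite. In this way we get a Lipschitz graph $\Gamma\supset D$.

Next, fix $s\leq t_0/2$. Apply Lemma~\ref{lcone}(b) to $(\mu')^N$ and to
the set of points in $\{|z-z_0|\leq\rho\}$ at which its hypothesis
holds. For every $x\in D$, this set eventually contains $\Pi_Nx$.
Letting $N\to\infty$, we get
$\int_DT_s\phi(\pi x)\,d\mu'(x)\leq C\int\phi\,d\gamma_Y$ for all
bounded continuous $\phi\geq0$ depending on finitely many coordinates.
Letting $s\downarrow0$ gives $\pi_\#(\mu'\res D)\leq C\gamma_Y$, and the
claim is proved.

The projection $\pi$ is injective on $\Gamma$, and
$\pi_\#(\Haus{\infty-k}\res\Gamma)$ is equivalent to $\gamma_Y$. Hence
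$\mu\res D\ll\Haus{\infty-k}\res D$, and by \eqref{identify} the density
equals $\theta$ wherever it is positive. By exhaustion, countably many
disjoint sets $D$ cover $\mu$-almost all of $X$. Let $\Sigma$ be the
part of their union where these densities are positive. Then (b) holds.
\end{proof}

\begin{remark}\label{rclassical}{\rm
Let $m$ satisfy \eqref{classical} in $\R^N$ with $s<N$. Then $m$-almost
all of $\R^N$ is covered by countably many compact sets $D$ such that
$m(D\cap B_r(x))\leq C_Dr^s$ for all $x$ and $r$. By \eqref{kernel}, the
measure $\mu=G_N\,m\res D$ is $(N-s)$-regular. Since
$1-e^{-t}=o(\sigma_t)$, the function $\Theta_t^\mu$ converges $\mu$-a.e.
to a constant multiple of the limit in \eqref{classical}. So
Theorem~\ref{tmain} contains the theorems of Marstrand and Preiss.}
\end{remark}

\section{Stationary varifolds}

In this section we prove Corollary~\ref{callard}. A varifold $V$ is
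stationary if
\begin{equation}\label{stationary}
\int\Bigl(\tr\bigl((I-Q)\nabla\xi(\Pi_Nx)\bigr)
-\Pi_Nx\cdot\xi(\Pi_Nx)\Bigr)\,dV(x,Q)=0
\end{equation}
for all $N$ and all $\xi\in C_c^1(\R^N;\R^N)$. The computation below is
Huisken's monotonicity formula \cite{Hui}, written for the Mehler
kernel.

\begin{proof}[Proof of Corollary~\ref{callard}]
Fix $N$ and $\bar x\in\R^N$, and let $\phi_t(y)$ be the Mehler kernel at
$(\bar x,y)$, so that $u_t^N(\bar x)=\int\phi_t\,d\mu^N$. It is a
Schwartz function of $y$, and it satisfies
$\partial_t\phi_t=\Delta\phi_t-y\cdot\nabla\phi_t$ and
$\nabla^2\log\phi_t=-\ell_t^{-2}I$. By a cutoff argument we can take
$\xi=\nabla\phi_t$ in \eqref{stationary}. We obtain
$$
\partial_tu_t^N(\bar x)=\int\tr(Q\nabla^2\phi_t)\,dV
\geq-\frac k{\ell_t^2}\,u_t^N(\bar x).
$$
Since $\partial_t\log\sigma_t=\ell_t^{-2}$, the function
$t\mapsto\Theta_t^{\mu^N}(\bar x)$ is nondecreasing. Its limit as
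$t\to\infty$ is $M:=(2\pi)^{k/2}\mu(X)$. Hence \eqref{growth} holds on
cylindrical sets, and therefore on all Borel sets. By
Lemma~\ref{lapprox}, $\Theta_t^\mu(x)$ is nondecreasing in $t$ for
$\mu$-a.e. $x$, so the limit $\theta$ exists. By Lemma~\ref{ldiff}, the
measure $\mu\res\{\theta>0\}$ has density $\theta$ as well. If it is not
zero, Theorem~\ref{tmain} applies to it.
\end{proof}

\end{document}
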